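\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathscr H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
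\newcommand{\bx}{\mathbf x}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathfrak d}
\newcommand{\gas}{\mathrm G}
\newcommand{\sys}{\mathrm S}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\sn}[1]{\llbracket #1\rrbracket}
\let\al\alpha \let\be\beta \let\la\lambda \let\La\Lambda \let\ep\epsilon

\begin{document}

\begin{center}
{\large\bf Quantum Brownian Motion in an Ideal Fermi Gas at Arbitrary Coupling}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
{\footnotesize\noindent{\bf Abstract:}
We study a quantum particle on $\Z^d$, $d\ge3$, that interacts through a smeared contact potential with an ideal non-relativistic Fermi gas filling $\R^d$. We prove that the particle diffuses for every non-zero coupling constant, every finite mass, and every positive density and temperature. All moments of $X_t/\sqrt t$ converge, at rate $t^{-1/2+\ep}$, to those of a non-degenerate Gaussian whose covariance is given by the Green--Kubo formula. The momentum distribution relaxes to that of the interacting Gibbs state. No kinetic limit is involved. The proof extracts dissipation from the fastest fermions in the gas, whose scattering is weak at any coupling.

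\medskip\noindent{\bf KEY WORDS:} diffusion, quantum Brownian motion, ideal gas, strong coupling\par}

\section{Introduction}

\subsection{Diffusion without a small parameter}

A particle placed in a gas should perform Brownian motion, whatever its mass and however strongly it interacts. To derive this from the Schr\"odinger equation, one must follow infinitely many degrees of freedom for an unlimited time, with no randomness except that of the initial state.

De Roeck, Fr\"ohlich and Pizzo \cite{DFP} achieved this for a lattice particle that is weakly coupled to a separate heat bath at each site. They point to two limitations of their result. Diffusion is expected to persist at large coupling, which their expansion does not reach. Their method also fails for a single medium filling three-dimensional space.

The two difficulties are of different kinds. At large coupling there is no Boltzmann equation to serve as a first approximation, and hence no visible source of dissipation. In a single medium the particle can meet again the excitations it has created, so that the memory of the reservoir decays only like a power of time. In this paper we overcome both difficulties when the medium is an ideal Fermi gas.

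\subsection{Informal description of the model and main results}

Let $\psi^*,\psi$ create and annihilate fermions in $\R^d$, and let $\phi_x$ be the translate by $x$ of a smooth form factor $\phi$. The Hamiltonian is
\begin{equation}\label{ham}
H=-\gamma\sum_{|x-y|=1}|x\rangle\langle y|+\int_{\R^d}k^2\,\psi^*(k)\psi(k)\,dk+\la\sum_{x\in\Z^d}|x\rangle\langle x|\otimes\psi^*(\phi_x)\psi(\phi_x).
\end{equation}
The particle starts near the origin, and the gas starts in equilibrium at inverse temperature $\be$ and chemical potential $\mu$. Let $X_t$ be the outcome of a position measurement at time $t$. We prove that, for $d\ge3$,
\[
X_t/\sqrt t\ \longrightarrow\ \text{a centered Gaussian with positive-definite covariance }D,
\]
in distribution and with all moments. The only condition is an ultraviolet condition on $\phi$. If $\hat\phi(k)=e^{-|k|^4}$, for instance, the result holds for \emph{all} $\gamma\neq0$, $\la\ne0$, $0<\be<\infty$ and $\mu\in\R$. The interaction may be attractive enough to bind a fermion, and the gas always contains fermions that are slower than the particle.

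\subsection{Related results}

The closest results concern bosonic reservoirs at small coupling. After \cite{DFP}, a single translation-invariant medium was treated by De Roeck and Fr\"ohlich \cite{DF} for $d\ge4$, and by De Roeck and Kupiainen \cite{DK} for $d\ge3$. In both papers the particle has a mass of order $\la^{-2}$ and an internal degree of freedom, and \cite{DK} poses the removal of the large mass as an open problem. The Einstein relation for independent reservoirs is proved in \cite{DFS}.

Diffusion without a smallness condition is known for quadratic Hamiltonians, which can be solved exactly \cite{FKM}, and for models in which Markovian noise is put in by hand \cite{KS,FS}. For static disorder, diffusion at small fixed coupling has been announced in \cite{And}.

For a tracer in an ideal gas, much of the literature concerns limiting regimes. Examples are the heavy classical particle \cite{DGL}, the quantum linear Boltzmann equation \cite{VH}, and the Fermi gas at high density \cite{JMPP}. Smeared interactions of continuum fermions, as in \eqref{ham}, are studied in \cite{GNRS}. Apart from quadratic models, we know of no published central limit theorem for a quantum particle in a Hamiltonian reservoir that holds without a small parameter.

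Our proof borrows several ideas. The use of a dissipative generator on a space that includes the environment follows \cite{KS}. Absorbing the incoming and outgoing waves goes back to Lax and Phillips \cite{LP}. The recovery of an interaction from high-velocity scattering is the method of Enss and Weder \cite{EW}. Our central estimate is a smoothness bound in the sense of Kato \cite{Kato}. The passage from the first term of a Dyson series to all terms, by halving time intervals, is in the spirit of Black, Drogin and Hern\'andez \cite{BDH}.

\subsection{Outline}

Section~\ref{sec:model} defines the model and Section~\ref{sec:result} states the results. In Section~\ref{sec:disc} we explain the method and deduce the results from two technical theorems, which are proved in Sections~\ref{sec:abs} and~\ref{sec:mem}. Appendix A contains the facts about the Gibbs state that we use.

\section{Model}\label{sec:model}

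\subsection{Conventions and notation}

Throughout, $d\ge3$. Scalar products are linear in the second argument, $\hat f$ is the unitary Fourier transform, and $\jp t=1+|t|$. We write $A\lesssim B$ for $A\le CB$. The constant $C$ may depend on the model, on the initial state, and on exponents such as $m$ or $\ep$ that appear in the estimate. It never depends on time.

\subsection{The particle}

On $\ell^2(\Z^d)$ we set $e_{xy}=|x\rangle\langle y|$ and $1_x=e_{xx}$. The position and momentum operators are $X$ and $P$. The kinetic energy is $H_\sys=-\gamma\sum_{|x-y|=1}e_{xy}$, with $\gamma\in\R\setminus\{0\}$.

\subsection{The gas}

Let $h=-\Delta$ on $L^2(\R^d)$, and write $f_x=f(\cdot-x)$. The fields satisfy $\{\psi(f),\psi^*(g)\}=\jp{f,g}$ and $\{\psi(f),\psi(g)\}=0$. The symbol $\psi^\#$ stands for $\psi$ or $\psi^*$. Fix $0<\be<\infty$ and $\mu\in\R$. The equilibrium state $\rho_\gas$ is the gauge-invariant quasi-free state with
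\[
\rho_\gas[\psi^*(f)\psi(g)]=\jp{g,nf},\qquad n=(1+e^{\be(h-\mu)})^{-1}.
\]
We work in its GNS representation, with Hilbert space $\mathscr F$, cyclic vector $\Omega$ and von Neumann algebra $\mathfrak M_\gas$.

\begin{assumption}[Form factor]\label{ass}
The function $e^{\be k^2}\hat\phi(k)$ is a Schwartz function, and $\hat\phi(k)\ne0$ for all sufficiently large $|k|$.
\end{assumption}

Examples are $\hat\phi(k)=e^{-c|k|^4}$ with any $c>0$, and $\hat\phi(k)=e^{-ck^2}$ with $c>\be$. There is no infrared condition.

\subsection{The dynamics}

An observable is an element $O$ of $\mathscr B(\ell^2(\Z^d))\otimes\mathfrak M_\gas$. It is a matrix with entries $O(x,y)\in\mathfrak M_\gas$. We write $O_y$ for its image under the joint translation of particle and gas by $y\in\Z^d$. Put
\[
J_x=1_x\,\psi(\phi_x),\qquad W=H_\sys+\la\sum_xJ_x^*J_x,\qquad \la\in\R\setminus\{0\}.
\]
Since $W$ is bounded, a convergent Dyson series around the free evolution of the gas defines the Heisenberg dynamics $\al_t(O)=e^{itH}Oe^{-itH}$. Its generator is $\delta=i[H,\cdot\,]$. The reduced Heisenberg dynamics is
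\[
\cZ_t(S)(x,y)=\rho_\gas[\al_t(S)(x,y)],\qquad S\in\mathscr B(\ell^2(\Z^d)).
\]

To describe equilibrium, define $E_s$ for $0\le s\le\be$ by
\begin{equation}\label{Es}
\frac{dE_s}{ds}=-E_sW_s,\quad E_0=1,\qquad W_s=H_\sys+\la\sum_x1_x\,\psi^*(e^{-sh}\phi_x)\psi(e^{sh}\phi_x).
\end{equation}
Formally $E_s=e^{-sH}e^{s(H-W)}$. The Gibbs state of the coupled system is defined on translation-invariant observables by
\[
\omega_\be(A)=\rho_\gas[(AE_\be)(0,0)]\,\big/\,\rho_\gas[E_\be(0,0)].
\]

\section{Result}\label{sec:result}

Let $\rho$ be a density matrix on $\ell^2(\Z^d)$ whose entries decay faster than any power of $|x|+|y|$. In the initial state $\rho\otimes\rho_\gas$, the position at time $t$ has the law $\mu_t(x)=\Tr[\rho\,\cZ_t(1_x)]$. In both theorems below, the parameters $\gamma\ne0$, $\la\ne0$, $\be$ and $\mu$ are arbitrary.

\begin{theorem}[Thermalization]\label{thm:eq}
Under Assumption~\ref{ass}, for every $\ep>0$ and every bounded function $\theta$ on the torus,
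\[
\big|\Tr[\rho\,\cZ_t(\theta(P))]-\omega_\be(\theta(P))\big|\lesssim t^{-1/2+\ep}\,\|\theta\|_{L^2},\qquad t\ge1.
\]
\end{theorem}

\begin{theorem}[Diffusion]\label{thm:diff}
Under Assumption~\ref{ass}, the limit
\begin{equation}\label{GK}
q\cdot Dq=\lim_{t\to\infty}\frac1t\int_0^t\!\!\int_0^t\omega_\be\big(\al_s(q\cdot\dot X)\,\al_{s'}(q\cdot\dot X)\big)\,ds\,ds',\qquad \dot X=i[H_\sys,X],
\end{equation}
exists for all $q\in\R^d$ and defines a positive-definite matrix $D$. Let $\Gamma_D$ be the centered Gaussian measure with covariance $D$. For every polynomial $Q$ and every $\ep>0$,
\begin{equation}\label{moments}
\sum_x\mu_t(x)\,Q(x/\sqrt t)=\int Q\,d\Gamma_D+O(t^{-1/2+\ep}),\qquad t\to\infty.
\end{equation}
In particular, $\sum_x\mu_t(x)e^{iq\cdot x/\sqrt t}\to e^{-q\cdot Dq/2}$ for all $q\in\R^d$.
\end{theorem}

\begin{remark}
Three features of the model are essential to the proof. The lattice bounds the speed of the particle, the gas contains arbitrarily fast fermions, and Fermi statistics makes the interaction bounded. We claim nothing about phonon reservoirs or about $d\le2$.
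\end{remark}

\section{Discussion and outline of the proof}\label{sec:disc}

\subsection{Observables as vectors}

Let $\HH=\ell^2(\Z^{2d};\mathscr F)$. An observable $A$ with finitely many non-zero entries defines the vector $(A(x_L,x_R)\Omega)_{x_L,x_R}$ in $\HH$. We use $\bx=(x_L,x_R)$ both for a point of $\Z^{2d}$ and for the corresponding multiplication operator, and $1_\bx$ for the projection onto that point. Let $\cP$ project onto $\{x_L=x_R\}$, and put $\cQ=1-\cP$. Let $\Pi$ project onto $\ell^2(\Z^{2d})\otimes\Omega$, the space of Hilbert--Schmidt observables of the particle alone.

For $O$ and $A$ of definite parity in the fields, put $O^LA=OA$ and $O^RA=\pm AO$, with the minus sign when both are odd. Set
\[
\ad O=O^L-O^R,\qquad |O|=\|O^L\|+\|O^R\|.
\]
Then $|OO'|\le|O||O'|$ and
\begin{equation}\label{leib}
\ad(OO')=O^L\ad O'\pm O'^R\ad O.
\end{equation}

The space $\mathscr F$ is a Fock space with vacuum $\Omega$ and annihilation operators $a_\pm(k)$ for particles and holes \cite{AW}. One has $\psi(k)=\sqrt{1-n}\,a_+(k)+\sqrt n\,a_-^*(k)$, and
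\begin{equation}\label{adpsi}
\ad\psi(f)=\int\overline{\hat f(k)}\,(1-n(k))^{-1/2}a_+(k)\,dk,\qquad
\ad\psi^*(f)=\int\hat f(k)\,n(k)^{-1/2}a_-(k)\,dk.
\end{equation}
Indeed, in each identity both sides annihilate $\Omega$ and have the same anticommutators with all fields. Below we write formulas for $a=a_+$ only. Those for $a_-$ are obtained by conjugating all phases and exchanging $J_x$ with $J_x^*$, and the estimates are the same.

The dynamics acts on $\HH$ by
\[
\cU_t=e^{it\cL},\qquad \cL=\cL_\gas+\ad W,\qquad \cL_\gas=\int k^2(a_+^*a_+-a_-^*a_-)\,dk.
\]
Thus $\cZ_t=\Pi\,\cU_t\Pi$, and $\al_t(O)^\nu=\cU_tO^\nu\cU_{-t}$ for $\nu\in\{L,R\}$. The group $\cU_t$ is not unitary, because $\rho_\gas$ is not an equilibrium state of the coupled system. The next lemma, proved in Appendix A, repairs this.

\begin{lemma}\label{lem:E}
The operator $\cE=E_\be^R/\rho_\gas[E_\be(0,0)]$ is bounded, positive and invertible, and has the following properties.
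\begin{enumerate}
\item[1)] The group $\cU_t$ is unitary for the scalar product $\jp{\cdot,\cdot}_\be=\jp{\cdot,\cE\,\cdot}$. In particular $\|\cU_t\|\lesssim1$ and $|\al_t(O)|\lesssim|O|$.
\item[2)] The operators $e^{\kappa\cdot\bx}\cE^{\pm1}e^{-\kappa\cdot\bx}$ are bounded uniformly for $\kappa\in\mathbb C^{2d}$ with $|\mathrm{Re}\,\kappa|\le1$. Moreover, $e^{ik\cdot x_R}[a(k),\cE^{\pm1}]$ is an operator-valued Schwartz function of $k$.
\item[3)] Let $\dagger$ denote the adjoint for $\jp{\cdot,\cdot}_\be$. Then $x_L^\dagger=x_L$, the operator $x_R^\dagger-x_R$ is bounded, and
\[
x_R^\dagger-x_R=-\be[\cL,x_R]+[\cL,\cB]\qquad\text{for a bounded }\cB.
\]
\end{enumerate}
\end{lemma}

\subsection{Translation invariance}

Lattice translations decompose $\HH$ into fibers labelled by a quasi-momentum $p$. The fiber at $p$ consists of the matrices $Ae^{ip\cdot X}$ with $A$ translation invariant. We identify such a matrix with its column $x_R=0$, an element of $\ell^2(\Z^d;\mathscr F)$. The matrix $e^{ip\cdot X}$ then becomes the vector $\one=\delta_0\otimes\Omega$, for every $p$.

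Let $\cB$ commute with translations, and let $\|1_\bx\cB1_{\bx'}\|$ decay exponentially in $|\bx-\bx'|$. A Fourier transform in $x_R$ shows that its fibers $\cB_p$ are smooth in $p$, that $\|\cB\|=\sup_p\|\cB_p\|$, and that $p$-derivatives correspond to commutators with $x_R$. We also note that
\begin{equation}\label{rank1}
(\cP\Pi)_p=|\one\rangle\langle\one|,\qquad(\cU_t)_0\one=\one.
\end{equation}

\subsection{Dissipation from fast fermions}

A fermion that leaves at a speed the particle cannot reach will never meet it again. A fast fermion that is still approaching has never met it. We may therefore add to the generator an absorber $\La$ for such fermions without changing the motion of the particle. This makes the dynamics dissipative, though at first only in a few distant modes of the gas.

The main point is that this dissipation controls the commutators with all the \emph{basic observables}
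\[
\mathfrak B=\{1_0,\ J_0,\ J_0^*\}\cup\{e_{0x}:|x|=1\}.
\]
Two short pulses of speed $w$ that cross at the origin measure $1_0$ up to an error $O(w^{-2})$, whatever $\la$ is. One time derivative of $1_0$ yields the hopping $e_{0x}$. A second one yields a difference of gas densities, and its commutator with another pulse yields $J_0$. Every error made on the way is a small multiple of the quantity being estimated, so the estimates close.

To state the result, fix $\ep\in(0,1)$ and a time $T\ge1$, and put $\tau=T^\ep$. We write $A\prec B$ if $A\lesssim\tau^cB$ with an exponent $c$ that does not depend on $\ep$. A quantity is \emph{negligible} if it is $O(T^{-m})$ for every $m$.

\begin{theorem}\label{thm:abs}
There is an operator $0\le\La\le1$ on $\HH$, depending on $\tau$ and commuting with $\bx$ and with translations, with the following properties. Put
\[
\cV^\pm_t=e^{t(\pm i\cL-\cE^{-1}\La)},\qquad
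\dd(\Psi)^2=\jp{\Psi,\La\Psi}+\sum_{O\in\mathfrak B}\sum_{y\in\Z^d}\|\ad(O_y)\Psi\|^2 .
\]
\begin{enumerate}
\item[1)] For $\cK\in\{1,\cE\}$, the norm $\|\Pi\cK(\cU_t-\cV_t^+)\Pi\|$ is negligible, uniformly in $0\le t\le T$.
\item[2)] For all $\Psi\in\HH$, one has $\int_0^T\dd(\cV_t^\pm\Psi)^2\,dt\prec\|\Psi\|^2$.
\item[3)] For fixed $m$ and $0\le t\le T$, every $m$-fold commutator of $\cV^\pm_t$ with components of $\bx$ has norm $\prec\jp t^{m/2}$.
\end{enumerate}
\end{theorem}

The operators $\cV_t^\pm$ are contractions for $\jp{\cdot,\cdot}_\be$, and $(\cV_t^+)^\dagger=\cV_t^-$.

\subsection{Loss of memory}

By Statement 3), the particle spreads at most diffusively, up to a factor $\tau^c$. Even a slow fermion then escapes from it, with the free dispersive decay $t^{-d/2}$. By Statement 2), the amplitudes for creating and reabsorbing an excitation of the gas are square integrable in time. These two facts give an approximate Markov property. One may measure the position and replace the gas by a fresh one, at a random intermediate time, with almost no effect.

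\begin{theorem}\label{thm:mem}
For $\cK\in\{1,\cE\}$, $\ep>0$ and $T\ge1$,
\[
\Big\|\Pi\cK\Big(\cU_T-\frac1T\int_0^T\cU_{T-s}\,\cP\Pi\,\cU_s\,ds\Big)\Pi\Big\|\lesssim T^{-1/2+\ep}.
\]
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:eq} and~\ref{thm:diff}]
In this proof, $\ep$ is an arbitrarily small number that may change from line to line. For a particle observable $S$ in the fiber $p$ we have $\Tr[\rho S]=\jp{\xi_p,S}$, where $\overline{\xi_p(z)}=\sum_y\rho(y,y+z)e^{ip\cdot y}$. The vector $\xi_p$ is smooth in $p$, and $\jp{\xi_0,\one}=1$.

\emph{Thermalization.} Apply Theorem~\ref{thm:mem} in the fiber $p=0$ to the vector $\theta(P)$. Pair the result with $\xi_0$ if $\cK=1$, and with $\one$ if $\cK=\cE$. By \eqref{rank1} and Lemma~\ref{lem:E}, both $\Tr[\rho\cZ_T(\theta(P))]$ and $\omega_\be(\theta(P))$ equal
\[
\frac1T\int_0^T\jp{\one,(\cZ_s)_0\,\theta(P)}\,ds+O(T^{-1/2+\ep}\|\theta\|_{L^2}).
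\]
This proves Theorem~\ref{thm:eq}.

\emph{A recursion for the moments.} Let $F^\rho_t(p)=\jp{\xi_p,(\cZ_t)_p\one}$ be the characteristic function of $\mu_t$. Let $F_t$ be the special case $\rho=1_0$, for which $\xi_p=\one$. Put also
\[
F_t^\be(p)=\jp{\one,(\cE\cU_t)_p\one}=\omega_\be(e^{-ip\cdot X}\al_t(e^{ip\cdot X})).
\]
If $F^\bullet$ is any of these functions, then, uniformly in $p$ and in $t\le T$,
\begin{equation}\label{Frec}
F^\bullet_T=\frac1T\int_0^TF^\bullet_{T-s}F_s\,ds+O(T^{-1/2+\ep}),\qquad|\nabla_p^mF^\bullet_t|\lesssim T^{m/2+\ep}.
\end{equation}
The first relation is Theorem~\ref{thm:mem} combined with \eqref{rank1}. The second holds with $\cV^+_t$ in place of $\cU_t$, by Theorem~\ref{thm:abs}. This replacement changes $F_t^\bullet$ by a negligible function whose derivatives are polynomially bounded in $T$, see \eqref{LR} below. The interpolation inequality $\|f^{(j)}\|_\infty\lesssim\|f\|_\infty^{1-j/m}\|f^{(m)}\|_\infty^{j/m}$ on lines shows that these derivatives are negligible too.

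Fix $q\in\R^d$ and set $m^\bullet_j(t)=(-i\partial_r)^jF^\bullet_t(rq)|_{r=0}$. Apply the same inequality, with $m$ large, to the error term in \eqref{Frec}. This gives
\begin{equation}\label{mrec}
m^\bullet_j(T)=\sum_{i=0}^j\binom ji\frac1T\int_0^Tm^\bullet_i(T-s)\,m_{j-i}(s)\,ds+O(T^{(j-1)/2+\ep}).
\end{equation}

\emph{Solution of the recursion.} Suppose that a continuous function satisfies $f(T)=\frac cT\int_0^Tf+O(T^b)$. Integrating the derivative of $T^{-c}\int_0^Tf$, we find
\begin{equation}\label{ode}
f(T)=O(T^b)\ \text{ if }b>c-1,\qquad f(T)=AT^{c-1}+O(T^b)\ \text{ if }b<c-1,
\end{equation}
for some constant $A$. Consider first $F^\bullet=F$, for which \eqref{mrec} has this form with $c=2$. For $j=1$ we get $m_1(T)=AT+O(T^\ep)$, and $A=0$ by \eqref{Frec}. For $j=2$ we then get
\begin{equation}\label{m2}
m_2(T)=(q\cdot Dq)\,T+O(T^{1/2+\ep}),
\end{equation}
which defines a matrix $D\ge0$.

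The moments $\bar m_j(t)$ of the centered Gaussian with variance $(q\cdot Dq)t$ satisfy \eqref{mrec} without error. By induction on $j\ge3$, the first case of \eqref{ode} gives $m_j-\bar m_j=O(T^{(j-1)/2+\ep})$. The same bound for $m_j^\bullet-\bar m_j$ follows by induction on $j\ge1$, now with $c=1$.

The powers $(q\cdot x)^j$ span all polynomials, so \eqref{moments} holds. The central limit theorem follows by the method of moments. Formula \eqref{GK} follows from $\mathrm{Re}\,m_2^\be(t)=\omega_\be\big((q\cdot(\al_t(X)-X))^2\big)$.

\emph{Positivity of $D$.} For $|x|=1$, let $S=\sum_ye_{y+x,y}$. At most two of the vectors $\ad(e_{y+x,y})\Psi$ are non-zero at a given $\bx$. Hence $\|\ad(S)\Psi\|\lesssim\dd(\Psi)$. Since $\ad S$ commutes with $\Pi$, Theorem~\ref{thm:abs} gives
\[
\Big\|\int_0^T\cZ_t^*(\ad S)^*(\ad S)\cZ_t\,dt\Big\|\lesssim T^\ep .
\]
For a particle observable $B$ in the fiber $p$, the $(x,0)$ entry of $\ad(S)B$ is $(1-e^{ip\cdot x})B(0,0)$. Taking $B=(\cZ_t)_p\one$ and summing over $x$, we obtain
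\[
|p|^2\int_0^T|F_t(p)|^2\,dt\lesssim T^\ep,\qquad|p|\le1.
\]
Suppose that $q\cdot Dq=0$ for a unit vector $q$, and take $p=T^{-1/3}q$. By \eqref{m2}, we have $1-\mathrm{Re}\,F_t(p)\le T^{-2/3}m_2(t)\to0$, uniformly in $t\le T$. Then $T^{1/3}\lesssim T^\ep$, a contradiction.
\end{proof}

\section{The absorber and proof of Theorem~\ref{thm:abs}}\label{sec:abs}

\subsection{Construction of the absorber}

\subsubsection{Finite speed}

Let $\cG=\pm i\cL-\cE^{-1}\La'$, where $0\le\La'\le1$ commutes with $\bx$. Only $\ad H_\sys$ and $\cE^{-1}$ fail to commute with $\bx$. By Lemma~\ref{lem:E}, the operator $e^{\kappa\cdot\bx}\cG e^{-\kappa\cdot\bx}-\cG$ is therefore uniformly bounded for $|\kappa|\le1$. Hence there is $v\ge1$, independent of $\La'$, such that
\begin{equation}\label{LR}
\|e^{\kappa\cdot\bx}e^{t\cG}e^{-\kappa\cdot\bx}\|\lesssim e^{vt},\qquad\|1_\bx e^{t\cG}1_{\bx'}\|\lesssim g_t(\bx-\bx'),\qquad g_t(x):=\min(1,e^{v|t|-|x|}).
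\end{equation}
We also take $v\ge e^2C_0$, where $C_0=(2d+1)\sup_t|\al_t(\delta1_0)|$.

\subsubsection{Fast pulses}

For $f\in L^2(\R^d)$, put $u_f(x,t)=\jp{\phi_x,e^{-ith}f}$. Differentiating in $t$ gives
\begin{equation}\label{cook}
\psi_t(f):=\al_t(\psi(e^{-ith}f))=\psi(f)-i\la\int_0^t\sum_x\overline{u_f(x,s)}\,\al_s(J_x)\,ds .
\end{equation}
We measure the interaction of $f$ with a particle that starts at the origin by
\[
\eta(f)=\int_\R\sum_x|u_f(x,t)|\,g_t(x)\,dt .
\]

Let $\vartheta\ge0$ be a non-zero smooth radial function supported in $\{|k|\le1/8\}$, and let $\mathrm e_1,\mathrm e_2$ be the first two unit vectors. For large $w\ge40v$, Assumption~\ref{ass} allows us to define
\[
\hat f^{\,w}_j(k)=w^{1-d}\,\vartheta(k/w-\mathrm e_j)\,\big/\,\overline{\hat\phi(k)},\qquad j=1,2.
\]
Then $u_j:=u_{f_j^w}$ is given by
\[
u_j(x,t)=w\int\vartheta(k-\mathrm e_j)\,e^{iwk\cdot x-iw^2tk^2}dk .
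\]
In particular $u_1(0,t)=u_2(0,t)$. We normalize $\vartheta$ so that $\int|u_1(0,t)|^2dt=1$; this integral does not depend on $w$.

Let $B_j$ be the ball of radius $1/2$ around $2\mathrm e_j$. The dispersive estimate gives $|u_j|\lesssim w\jp{w^2t}^{-d/2}$. For $x\notin wtB_j$, integration by parts gives $|u_j|\lesssim w\jp{w|x|+w^2|t|}^{-m}$. Thus, for all $m$ and uniformly in $w$,
\begin{equation}\label{pulse}
|u_j(x,t)|\lesssim w\jp{w^2t}^{-d/2}\jp{\dist(x,wtB_j)}^{-m},\qquad|u_1u_2|(x,t)\lesssim w^2\jp{w|x|+w^2|t|}^{-m}.
\end{equation}

\begin{lemma}\label{lem:pulse}
Uniformly in $w$,
\[
\iint\sum_{x,y}|u_1(x,t)|\,|u_2(y,s)|\,g_{t-s}(x-y)\,ds\,dt\lesssim w^{-2},\qquad\eta(f_1^w)\lesssim w^{-1}.
\]
\end{lemma}

\begin{proof}
Put $r=\dist(x,wtB_1)+\dist(y,wsB_2)+(|x-y|-v|t-s|)_+$. Since $\dist(tB_1,sB_2)\ge0.9(|t|+|s|)$, we have $(0.9w-v)(|t|+|s|)\le r$. Hence $|x|+|y|\lesssim r$. By \eqref{pulse}, the sum over $x,y$ is $\lesssim w^2\jp{w^2t}^{-d/2}\jp{w^2s}^{-d/2}$. Its integral is $O(w^{-2})$, because $d\ge3$. The same argument with $y=0$ and $s=0$ gives $\sum_x|u_1(x,t)|g_t(x)\lesssim w\jp{w^2t}^{-d/2}$, and hence the second claim.
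\end{proof}

We shall use four wave packets. They depend on two speeds $w,w'$, which are fixed at the end of Section~\ref{sec:close}, independently of $T$ and $\ep$.
\begin{itemize}
\item $f_1=f_1^w$ and $f_2=f_2^w$.
\item $f_3$ is the multiple of $f_1^{w'}$ with $\jp{f_3,\phi}=1$. By the estimates above, $\eta(f_3)\lesssim w'^{-2}$, and $|\jp{f_3,\phi_x}|\lesssim w'^{-2}$ for $|x|=1$.
\item $f_4=h\phi-\zeta(h)\phi$, where $\zeta\in C_c^\infty(\R)$ satisfies $\zeta(s)=s$ on $[0,(14v)^2]$. Integration by parts shows that $u_{f_4}(x,t)$ decays rapidly in $t$ for $|x|\le2v|t|$. Hence $\eta(f_4)<\infty$.
\end{itemize}
Each $\hat f_j$ is supported in $\{|k|\ge14v\}$, and each $e^{\be h}f_j$ is a Schwartz function.

\subsubsection{The operator $\La$}

The positions $x_L$ and $x_R$ may be far apart, and a pulse aimed at one of them must avoid the other. We arrange this with the height function $b(x)=x^1-x^2$. The pulse $f_1$ leaves towards $b=+\infty$, and $f_2$ arrives from $b=+\infty$. We aim both at the higher of the two positions. Accordingly, put
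\[
\Sigma_1=\Sigma_2=\{x_L=0,\ b(x_R)\le0\}\cup\{x_R=0,\ b(x_L)\le0\},\qquad\Sigma_3=\Sigma_4=\{(0,0)\}.
\]
Let $\chi_{j,y}$ project onto the points $\bx$ within distance $6v\tau$ of $\Sigma_j+(y,y)$. Put $\tau_2=-\tau$, and $\tau_j=\tau$ for $j=1,3,4$. With $f_{j,y}$ the translate of $f_j$ by $y$, define
\[
\cA^\#_{j,y}=\chi_{j,y}\ad\psi^\#(e^{-i\tau_jh}f_{j,y}),\qquad\La=c_0\tau^{-d}\sum_{j,y,\#}(\cA_{j,y}^\#)^*\cA^\#_{j,y}.
\]
At a given $\bx$, only sites $y=x_\nu+z$ with $\nu\in\{L,R\}$ and $|z|\le6v\tau$ contribute. We can therefore choose $c_0=c_0(w,w')>0$ so that $\La\le1$. Write $\La=\La_{\rm in}+\La_{\rm out}$, where $\La_{\rm in}$ contains the terms with $j=2$.

\subsection{Proof of Statement 1)}

\begin{lemma}\label{lem:pull}
Let $\cG=\pm i\cL-\cE^{-1}\La'$ with $\La'\in\{0,\La_{\rm in},\La\}$. Then
\begin{equation}\label{pull}
a(k)e^{t\cG}=e^{\pm itk^2}e^{t\cG}a(k)+\int_0^te^{\pm isk^2}e^{s\cG}\,\cS(k)\,e^{(t-s)\cG}\,ds .
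\end{equation}
The source $\cS(k)$ is a sum of $O(\tau^d)$ terms of the form
\begin{equation}\label{source}
e^{i\sigma k^2}e^{-ik\cdot(x_\nu+z)}\cY(k),\qquad\text{with}\quad\|\nabla_k^l\cY(k)\Psi\|\lesssim\jp k^{-m}\dd(\Psi)\quad\text{for all }l,m.
\end{equation}
Here $\nu\in\{L,R\}$, $|z|\le6v\tau$ and $\sigma\in\{0,\tau,-\tau\}$. The value $\sigma=\tau$ arises only from $\La_{\rm in}$, and $\sigma=-\tau$ only from $\La_{\rm out}$.
\end{lemma}

\begin{proof}
Equation \eqref{pull}, smeared in $k$, is Duhamel's formula with $\cS(k)=[a(k),\cG]\mp ik^2a(k)$. By \eqref{adpsi} and \eqref{cook},
\[
\cS(k)=\pm i\la\sqrt{1-n(k)}\,\hat\phi(k)\sum_ye^{-ik\cdot y}\ad J_y-[a(k),\cE^{-1}]\La'-\cE^{-1}[a(k),\La'].
\]
The sum over $y$ equals
\[
e^{-ik\cdot x_L}\sum_y1_y^L\ad J_y+e^{-ik\cdot x_R}\sum_y(1-1^L_y)\ad J_y .
\]
In each of these two sums the terms have orthogonal ranges, so the sum is bounded by $\dd$. The second term of $\cS(k)$ is covered by Lemma~\ref{lem:E}.

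For the third term, let $\cA=\cA_{j,y}$. Then
\[
[a(k),\cA^*\cA]=e^{-i\tau_jk^2}e^{-ik\cdot y}\hat f_j(k)(1-n(k))^{-1/2}\cA .
\]
Write $y=x_\nu+z$, taking $\nu=L$ when possible, and move $e^{-ik\cdot x_\nu}$ to the left of $\cE^{-1}$. This conjugates $\cE^{-1}$ by $e^{ik\cdot x_\nu}$. By Lemma~\ref{lem:E} and Cauchy's estimate, the result has bounded $k$-derivatives.
\end{proof}

Let $\xi,\xi_0\in\mathrm{Ran}\,\Pi$ be unit vectors, and put $\xi'=\cE^{-1}\cK\xi$. Let $\cV_t^0$ be the semigroup generated by $i\cL-\cE^{-1}\La_{\rm in}$. Two applications of Duhamel's formula give
\[
\jp{\xi,\cK(\cU_t-\cV^+_t)\xi_0}=\int_0^t\Big(\jp{\La_{\rm in}\cU_{s-t}\xi',\cV_s^0\xi_0}+\jp{\cV^-_{t-s}\xi',\La_{\rm out}\cV^0_s\xi_0}\Big)ds .
\]
It thus suffices to show that $\La_{\rm out}\cV^0_t\xi_0$ and $\La_{\rm in}\cU_{-t}\xi'$ are $O(\tau^{-m})$ for every $m$, uniformly in $t\ge0$.

Consider $\cA_{j,y}\cV_t^0\xi_0$ with $j\ne2$. At the cost of a factor $O(\tau^d)$, we may take $y=x_\nu+z$ with $\nu$ and $z$ fixed. Insert \eqref{adpsi} and \eqref{pull}, and use $a(k)\xi_0=0$ and $\dd(\Psi)\lesssim\|\Psi\|$. Split the propagator $\cV^0_s$ to the left of the source into blocks $1_\bx\cV_s^01_{\bx'}$, grouped according to the displacement $\bx-\bx'$. By \eqref{LR}, the displacements larger than $2v(\tau+s)$ contribute $O(e^{-c(\tau+s)})$.

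For each of the $O((\tau+s)^{2d})$ other displacements, the $k$-integral has a Schwartz amplitude and the phase
\[
\Phi(k)=(\tau+s+\sigma)k^2+k\cdot r,\qquad r=y-x'_{\nu'}-z',\qquad\sigma\in\{0,\tau\},
\]
where $\nu',z',\sigma$ label the term of the source. There are two cases.
\begin{itemize}
\item If $j=3,4$, the cutoff $\chi_{j,y}$ forces $|r|\le14v(\tau+s)$. Hence $|\nabla\Phi|\ge(\tau+s)|k|$ on the support of $\hat f_j$.
\item If $j=1$, the cutoff forces $b(r)\ge-20v(\tau+s)$. On the support of $\hat f_1$ we have $b(k)\ge w/2$, and so $b(\nabla\Phi)\ge20v(\tau+s)$.
\end{itemize}
The Hessian of $\Phi$ is $O(\tau+s)$. In both cases, integration by parts shows that the $k$-integral is $O((\tau+s)^{-m})$ in norm, for every $m$. Summing over displacements and integrating over $s$ proves the first claim.

For $\cA_{2,y}\cU_{-t}\xi'$, the phase is $-(\tau+s)k^2+k\cdot r$, and $b(k)\le-w/2$ on the support of $\hat f_2$. Again $b(\nabla\Phi)\ge20v(\tau+s)$. The first term of \eqref{pull} now contains $a(k)\xi'$, which is $0$ or $[a(k),\cE^{-1}]\xi$. By Lemma~\ref{lem:E}, it can be treated as a source at $s=t$. This proves Statement 1). \qed

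\subsection{Proof of Statement 2)}\label{sec:close}

In this subsection, the constants in $\lesssim$ do \emph{not} depend on $w$ or $w'$. We let $M\ge\tau$ denote a quantity of the form $C\tau^d$, where $C$ may depend on $w$, $w'$ and $\ep$.

\subsubsection{A seminorm on observables}

Fix a sign and write $\Psi_s=\cV_s^\pm\Psi$. For a bounded operator $\cB$ from $\HH$ into any Hilbert space, put
\[
\|\cB\|_T=\sup_{\|\Psi\|=1}\Big(\int_0^T\|\cB\Psi_s\|^2ds\Big)^{1/2}.
\]
Since $\frac d{ds}\|\Psi_s\|_\be^2=-2\jp{\Psi_s,\La\Psi_s}$, we have $\|\La^{1/2}\|_T\lesssim1$. Moreover,
\begin{equation}\label{shift}
\|\cB\,\cU_t\|_T\lesssim\|\cB\|_T+\jp t\|\cB\|,\qquad t\in\R.
\end{equation}
Indeed, if $s$ and $s\pm t$ lie in $[0,T]$, then Duhamel's formula gives $\|\cU_t\Psi_s-\Psi_{s\pm t}\|\lesssim|\int_s^{s\pm t}\|\La^{1/2}\Psi_u\|\,du|$. The $L^2(ds)$ norm of the right side is $\lesssim|t|$. The remaining values of $s$ form a set of measure at most $|t|$.

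For an observable $O$, let $\sn O$ be the $\|\cdot\|_T$ norm of the map $\Psi\mapsto(\ad(O_y)\Psi)_{y}\in\ell^2(\Z^d;\HH)$. This seminorm is translation invariant. By \eqref{leib} and \eqref{shift},
\begin{align}
\sn{OO'}&\le|O|\,\sn{O'}+|O'|\,\sn O,\label{r1}\\
\sn{\al_t(O)}&\lesssim\sn O+\jp t|O|\qquad\text{if }O=1_xO1_y\text{ for some }x,y.\label{r2}
\end{align}
The number
\[
G=\sum_{O\in\mathfrak B}\sn O
\]
is finite, because $T$ is. Statement 2) follows once we show that $G\le M$.

\begin{lemma}\label{lem:chain}
Let $l\le3$. For $i\le l$, let $O_i=1_{x_i}O_i1_{x_i}$ satisfy $|O_i|\lesssim1$, and let $|t_i|\le t$. Then
\[
\sn{\al_{t_1}(O_1)\cdots\al_{t_l}(O_l)}\lesssim\Big(G+\jp t+\sum_i\sn{O_i}\Big)\prod_{i<l}g_{t_{i+1}-t_i}(x_{i+1}-x_i).
\]
\end{lemma}

\begin{proof}
Between consecutive factors we may insert $\al_{t_i}(1_{x_i})\al_{t_{i+1}}(1_{x_{i+1}})$. By \eqref{r1} and \eqref{r2}, it suffices to show that $K=\al_s(1_x)\al_{s'}(1_y)$, with $|s|,|s'|\le t$, satisfies
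\[
|K|\lesssim g_{s-s'}(x-y),\qquad\sn K\lesssim(G+\jp t)\,g_{s-s'}(x-y).
\]
Both bounds are clear with $g$ replaced by $1$. If $x\ne y$, then
\[
K=\sum_{|x'-x|\le1}\int_{s'}^s\al_u(\delta1_x)\,\al_u(1_{x'})\,\al_{s'}(1_y)\,du ,
\]
and $\delta1_x=i[H_\sys,1_x]$ is a linear combination of translates of basic observables. Iterate this identity $r$ times, where $r\ge|x-y|$ is the graph distance from $x$ to $y$. By \eqref{r1} and \eqref{r2}, both bounds then hold with $g$ replaced by $(r+2)(C_0|s-s'|)^r/r!$. This is $\lesssim e^{v|s-s'|-r}$.
\end{proof}

The next lemma is the only place in this subsection where the form of $\La$ matters. Recall the notation $\psi_t(f)$ from \eqref{cook}.

\begin{lemma}\label{lem:absorbed}
Let $\Theta_y$, $y\in\Z^d$, project onto mutually disjoint sets contained in $\Sigma_j+(y,y)$. Let $\cB_y=1$, or $\cB_y=\ad\psi^\#_{\tau_i}(f_{i,y})$ for some $i$. Then
\[
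\big\|\big(\Theta_y\,\cB_y\ad\psi^\#_{\tau_j}(f_{j,y})\big)_y\big\|_T\le M .
\]
\end{lemma}

\begin{proof}
We have $\ad\psi^\#_{\tau_j}(f_{j,y})=\cU_{\tau_j}\ad\psi^\#(e^{-i\tau_jh}f_{j,y})\,\cU_{-\tau_j}$, and the middle factor commutes with $\bx$. By the first bound in \eqref{LR}, the blocks of $\cB_y\cU_{\tau_j}$ are $O(e^{3v\tau-|\bx-\bx'|})$, uniformly in $y$. Each $\bx$ belongs to at most one $\Theta_y$. By Schur's test, we may therefore insert $\chi_{j,y}$ in front of the middle factor, with an error $O(e^{-c\tau})$ in norm. Up to a constant depending on $w,w'$, what remains is bounded by $\tau^{d/2}\|\La^{1/2}\cU_{-\tau_j}\|_T$. By \eqref{shift}, this is $\lesssim\tau^{d/2+1}$.
\end{proof}

\subsubsection{Closing the estimates}

\emph{Step 1: the position.} Put $B=\frac i\la\{\psi_\tau(f_1),\psi^*_{-\tau}(f_2)\}$. Use \eqref{cook} to expand $\psi_\tau(f_1)$ from time $-\tau$, and then to expand $\psi^*_{-\tau}(f_2)$ from the intermediate time $t$. Since $\jp{f_1,f_2}=0$, we obtain the exact formula
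\begin{align*}
B={}&\int_{-\tau}^\tau dt\sum_x\overline{u_1(x,t)}\,u_2(x,t)\,\al_t(1_x)\\
&-i\la\int_{-\tau}^\tau dt\int_{-\tau}^tds\sum_{x,y}\overline{u_1(x,t)}\,u_2(y,s)\,\{\al_t(J_x),\al_s(J^*_y)\}.
\end{align*}
By Lemmas~\ref{lem:pulse} and~\ref{lem:chain}, the second line has seminorm $\lesssim w^{-2}(G+\tau)$. In the first line, \eqref{r2} gives $\sn{\al_t(1_x)}\lesssim G+\tau$ and $\sn{\al_t(1_0)-1_0}\lesssim|t|(G+\tau)$. By \eqref{pulse} and the normalization of $\vartheta$, we conclude that
\[
\sn{B-1_0}\lesssim w^{-2}(G+\tau).
\]

Let $\Theta_y$ project onto the points with $x_L\ne x_R$ for which $y$ is the higher of $x_L,x_R$ with respect to $b$. In case of a tie we take $y=x_L$. Then
\[
\sum_y\|\ad(1_y)\Psi\|^2=2\|\cQ\Psi\|^2=2\sum_y\|\Theta_y\ad(1_y)\Psi\|^2 .
\]
On the right side, write $1_y=B_y-(B-1_0)_y$. By \eqref{leib}, we have $\ad B_y=\frac i\la\{\ad\psi_\tau(f_{1,y}),\ad\psi^*_{-\tau}(f_{2,y})\}$, and Lemma~\ref{lem:absorbed} applies to both products in this anticommutator. Hence
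\begin{equation}\label{s1}
\sn{1_0}\lesssim w^{-2}G+M .
\end{equation}

\emph{Step 2: fast fields.} Let $f=f_3$ or $f=f_4$. By \eqref{cook},
\[
1_0\psi(f)=1_0\psi_\tau(f)1_0+i\la\int_0^\tau\sum_x\overline{u_f(x,s)}\,1_0\al_s(J_x)1_0\,ds .
\]
Lemma~\ref{lem:chain} bounds the seminorm of the integral by $C\eta(f)(G+\tau)$. By \eqref{leib}, the operator $\ad(1_0\psi_\tau(f)1_0)$ is the sum of $1_{(0,0)}\ad\psi_\tau(f)$ and two terms that end with $\ad1_0$. Lemma~\ref{lem:absorbed}, with $\Theta_y=1_{(y,y)}$, applies to the former. The same argument works for $\psi^*$. Thus
\begin{equation}\label{s2}
\sn{1_0\psi^\#(f)}\lesssim\eta(f)\,G+|\psi^\#(f)|\,\sn{1_0}+M .
\end{equation}

\emph{Step 3: regularity in time.} We claim that
\begin{equation}\label{s3}
\sn{1_0\psi^\#(h\phi)}\lesssim G+M .
\end{equation}
The part $f_4$ of $h\phi$ does not depend on $w,w'$ and is covered by \eqref{s2}. The part $\zeta(h)\phi$ is an integral of $e^{-ith}\phi$ against a Schwartz function of $t$. By \eqref{cook},
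\[
1_0\psi(e^{-ith}\phi)=\sum_x1_0\,\al_{-t}(1_x\psi(\phi))\,1_0-i\la\int_0^t\sum_x\overline{u_\phi(x,s)}\,1_0\,\al_{s-t}(J_x)\,1_0\,ds .
\]
Here $1_x\psi(\phi)=e_{x0}J_0e_{0x}$. Writing $e_{0x}$ as a product of nearest-neighbour hops, we get $\sn{1_x\psi(\phi)}\lesssim\jp xG$. Lemma~\ref{lem:chain} now gives $\sn{1_0\psi^\#(e^{-ith}\phi)}\lesssim\jp t^{d+2}(G+1)$, and \eqref{s3} follows.

\emph{Step 4: hopping and density.} Let $|x|=1$ and $N_y=\psi^*(\phi_y)\psi(\phi_y)$. We have $\delta e_{yz}=i[H_\sys,e_{yz}]+i\la(N_y-N_z)e_{yz}$. Therefore
\begin{equation}\label{alg}
e_{0x}=(i\gamma)^{-1}(\delta1_0)\,1_x,\qquad N:=1_0(N_0-N_x)=(i\la)^{-1}1_0\,(\delta e_{0x})\,e_{x0}.
\end{equation}
For $O\in\{1_0,e_{0x}\}$, the observable $\delta^2O$ is a fixed polynomial in translates of basic observables and of $1_0\psi^\#(h\phi)$. By \eqref{r1}, \eqref{r2} and \eqref{s3}, it satisfies $\sn{\al_s(\delta^2O)}\lesssim G+M$ for $|s|\le1$. Taylor's formula
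\[
t\,\delta O=\al_t(O)-O-\int_0^t(t-s)\,\al_s(\delta^2O)\,ds
\]
then gives $\sn{\delta O}\lesssim t^{-1}(\sn O+M)+tG$ for $0<t\le1$. Let $0<\kappa\le1$. Use this bound with $t=\kappa^2$ for $O=1_0$, and then with $t=\kappa$ for $O=e_{0x}$. By \eqref{alg},
\begin{equation}\label{s4}
\sn{e_{0x}}+\sn N\lesssim\kappa^{-3}(\sn{1_0}+M)+\kappa G .
\end{equation}

\emph{Step 5: the field at the particle.} The anticommutation relations give
\[
J_0=[1_0\psi(f_3),N]+\jp{f_3,\phi_x}\,e_{0x}J_xe_{x0}.
\]
Put $A=1+|\psi(f_3)|+|\psi^*(f_3)|$. This number depends on $w'$ but not on $w$. By \eqref{r1} and \eqref{s2}, applied to this identity and to its adjoint,
\begin{equation}\label{s5}
\sn{J_0}+\sn{J_0^*}\lesssim A(\sn N+\sn{1_0})+w'^{-2}G+M .
\end{equation}

Combining \eqref{s1}, \eqref{s4} and \eqref{s5}, we find
\[
G\le C\big(w'^{-2}+A\kappa+A\kappa^{-3}w^{-2}\big)G+CA\kappa^{-3}M ,
\]
where $C$ is independent of $w,w',\kappa,T$ and $\ep$. Choose first $w'$ large, then $\kappa$ small, and then $w$ large, so that the coefficient of $G$ is at most $1/2$. Since $G$ is finite, this proves Statement 2). \qed

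\subsection{Proof of Statement 3)}

Since $\cV_t^-=\cE^{-1}(\cV^+_t)^*\cE$, Lemma~\ref{lem:E} allows us to treat only $\cV_t=\cV_t^+$. Let $\cG$ be its generator. Call a bounded operator $\cB$ \emph{fluctuating} if
\[
\Big\|\int_0^t\cV_{t-s}\,\cB\,\cV_s\,ds\Big\|\prec\jp t^{1/2},\qquad0\le t\le T.
\]
Let $\|\cB\|\lesssim1$. By Statement 2) and the Cauchy--Schwarz inequality, $\cB\cQ$ and $\cB\La$ are fluctuating. Taking adjoints and using Statement 2) for $\cV^-$, we see that $\cQ^\dagger\cB$ and $\cE^{-1}\La\cB$ are fluctuating too. So is $[\cL,\cB]$, whenever it is bounded, because $[\cG,\cB]$ integrates to $[\cV_t,\cB]$.

We now show that both velocities $[\cL,x_R]$ and $[\cL,x_L]$ are fluctuating. Fix a coordinate direction and let $z$ be that component of $x_L-x_R$. The operator $\cB=z-z^\dagger=x_R^\dagger-x_R$ is bounded. Since $z\cP=0$, we have $\cP^\dagger\cB\cP=0$. Thus $\cB=\cB\cQ+\cQ^\dagger\cB\cP$ is fluctuating. By Statement 3) of Lemma~\ref{lem:E}, so is $[\cL,x_R]$.

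Next, $\cL$ changes $z$ by at most one, so $[\cL,z-\operatorname{sgn}z]\,\cP=0$. Hence
\[
[\cL,z]=[\cL,\operatorname{sgn}z]+[\cL,z-\operatorname{sgn}z]\,\cQ
\]
is fluctuating, and so is $[\cL,x_L]$. Consequently $[\cG,x_\nu]=i[\cL,x_\nu]-[\cE^{-1},x_\nu]\La$ is fluctuating for $\nu\in\{L,R\}$. By Duhamel's formula, this is Statement 3) for $m=1$.

Let $n_m(t)$ be the largest norm of an $m$-fold commutator of $\cV_t$ with components of $\bx$, computed for $\jp{\cdot,\cdot}_\be$. Then $n_0\le1$, and $n_m(t)\lesssim1$ for $t\le1$ by \eqref{LR}. The identity $\cV_{2t}=\cV_t\cV_t$ gives, for $m\ge2$,
\[
n_m(2t)\le2n_m(t)+2^m\max_{0<i<m}n_i(t)\,n_{m-i}(t).
\]
Iterating this bound and using induction on $m$, we get $n_m(t)\prec\jp t^{m/2}\log(2+t)$. Since $\log(2+T)\lesssim\tau$, the proof of Theorem~\ref{thm:abs} is complete. \qed

\section{Proof of Theorem~\ref{thm:mem}}\label{sec:mem}

The projections $\cP$ and $\Pi$ commute. By Statement 1) of Theorem~\ref{thm:abs}, we may therefore replace $\cU$ by $\cV^+$ in all three places. Let $\xi,\xi_0\in\mathrm{Ran}\,\Pi$ be unit vectors, and put
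\[
\Psi_s=\cV_s^+\xi_0,\qquad\Xi_t=\cV^-_t\xi',\qquad\xi'=\cE^{-1}\cK\xi .
\]
Since the exponent $\ep$ in $\tau=T^\ep$ is arbitrary, it suffices to prove that
\begin{equation}\label{goal}
\int_0^T\big|\jp{\cE\,\Xi_{T-s},(1-\cP\Pi)\Psi_s}\big|\,ds\prec\sqrt T .
\end{equation}

Write $1-\cP\Pi=\cQ+\cP(1-\Pi)$. The term with $\cQ$ contributes at most $C\int_0^T\dd(\Psi_s)\,ds\prec\sqrt T$. For the other term, let $\cN$ be the number operator on $\mathscr F$ and put $t=T-s$. Then
\begin{equation}\label{oneline}
\jp{\cE\Xi_t,\cP(1-\Pi)\Psi_s}=\sum_\pm\int\big\langle a_\pm(k)\cE\Xi_t,\ \cP(\cN+1)^{-1}a_\pm(k)\Psi_s\big\rangle\,dk .
\end{equation}
Let $\cS^\pm$ be the sources of Lemma~\ref{lem:pull} for $\cV^\pm$. We have
\begin{align}
a(k)\Psi_s&=\int_0^se^{iuk^2}\cV^+_u\cS^+(k)\Psi_{s-u}\,du,\nonumber\\
a(k)\cE\Xi_t&=\int_0^te^{-iu'k^2}\cE\cV^-_{u'}\cS^-(k)\Xi_{t-u'}\,du'+[a(k),\cE]\Xi_t+e^{-itk^2}\cE\cV^-_ta(k)\xi'.\label{aXi}
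\end{align}

Consider first the pairing of the two integrals, at fixed $u$ and $u'$. Choose one term \eqref{source} from each source. Write these terms as $e^{-ik\cdot x_\nu}\tilde\cY(k)$ and $e^{-ik\cdot x_{\nu'}}\tilde\cY'(k)$, where $\tilde\cY,\tilde\cY'$ include the phases $e^{i\sigma k^2-ik\cdot z}$. The contribution to \eqref{oneline} is then $\int e^{i(u+u')k^2}I(k)\,dk$, with
\[
I(k)=\Big\langle\big(e^{ik\cdot x_{\nu'}}\cE\cV^-_{u'}e^{-ik\cdot x_{\nu'}}\big)\tilde\cY'(k)\Xi_{t-u'},\ \cP(\cN+1)^{-1}\big(e^{ik\cdot x_\nu}\cV^+_ue^{-ik\cdot x_\nu}\big)\tilde\cY(k)\Psi_{s-u}\Big\rangle .
\]
The two inserted factors $e^{ik\cdot x_{\nu'}}$ and $e^{ik\cdot x_\nu}$ cancel, because $x_L=x_R$ on the range of $\cP$.

The $k$-derivatives of the conjugated propagators are conjugates of commutators with $\bx$. Statement 3) of Theorem~\ref{thm:abs} and \eqref{source} therefore give, for $l\le d+1$,
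\[
|\nabla^lI(k)|\prec\jp{u+u'}^{l/2}\jp k^{-d-1}\,\dd(\Xi_{t-u'})\,\dd(\Psi_{s-u}).
\]
If $u+u'\ge1$, substitute $k=q/\sqrt{u+u'}$. Then integrate by parts $d+1$ times with the operator $(1+q^2)^{-1}(1-\frac i2q\cdot\nabla_q)$, which leaves $e^{iq^2}$ invariant. Each step gains a factor $\jp q^{-1}$. Hence
\[
\Big|\int e^{i(u+u')k^2}I(k)\,dk\Big|\prec\jp{u+u'}^{-d/2}\,\dd(\Xi_{t-u'})\,\dd(\Psi_{s-u}).
\]
For $u+u'\le1$ this bound is immediate.

By Lemma~\ref{lem:E}, the last two terms of \eqref{aXi} can be treated in the same way. They correspond to $u'=0$ and $u'=t$, with $\dd(\Xi_{t-u'})$ replaced by $1$. Setting $r=s-u$ and $r'=s+u'$, we find that the modulus of \eqref{oneline} is
\[
\prec\ \int_0^s\jp{s-r}^{-d/2}\dd(\Psi_r)\,dr+\int_0^sdr\int_s^Tdr'\,\jp{r'-r}^{-d/2}\,\dd(\Psi_r)\,\dd(\Xi_{T-r'}).
\]

Now integrate over $s\in[0,T]$. The first term gives at most $C\int_0^T\dd(\Psi_r)\,dr\prec\sqrt T$. In the second term, the $s$-integral produces a factor $r'-r$. By Young's inequality and Statement 2) of Theorem~\ref{thm:abs}, this term gives
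\[
\prec\int_0^T\jp u^{1-d/2}\,du\lesssim\sqrt T,
\]
because $d\ge3$. This proves \eqref{goal}. \qed

\section*{APPENDIX A}

We prove Lemma~\ref{lem:E}. The argument is Araki's perturbation theory of KMS states \cite[Section 5.4]{BR}, written out for our model.

By \eqref{adpsi}, the operators $\psi^\#(f)^R$ are explicit linear combinations of $a_\pm$ and $a_\pm^*$. The formulas show that $(\psi(f)^R)^*=-\psi^*(e^{-\be(h-\mu)}f)^R$. Together with Assumption~\ref{ass}, this has two consequences for the operators $W_s$ of \eqref{Es}, uniformly in $0\le s\le\be$. First, $W_s^R$ is bounded and $(W_s^R)^*=W^R_{\be-s}$. Second, $e^{ik\cdot x_R}[a(k),W^R_s]$ is a Schwartz function of $k$.

The operators $R_s=E_s^R$ solve $\frac d{ds}R_s=-W_s^RR_s$ with $R_0=1$, so they are bounded and invertible. The symmetry of $W_s^R$ implies $R_\be R_{\be/2}^{-1}=R_{\be/2}^*$. Hence $R_\be=R_{\be/2}^*R_{\be/2}$ is positive and invertible. In particular, $\rho_\gas[E_\be(0,0)]=\jp{\one,(R_\be)_0\one}>0$.

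\emph{Statement 1).} Put $\cL_s=\cL_\gas+W^L-W_s^R$, so that $\cL_0=\cL$. We have $\frac d{ds}W_s^R=-[\cL_\gas,W_s^R]=-[\cL_s,W^R_s]$. It follows that $\cL_sR_s$ and $R_s\cL$ solve the same differential equation with the same initial value. Therefore
\[
\cL_sR_s=R_s\cL .
\]
The operator $\cL_{\be/2}$ is self-adjoint. Thus $\cU_t$ preserves $\|R_{\be/2}\Psi\|$, which is a multiple of $\|\Psi\|_\be$.

\emph{Statement 2).} Conjugation by $e^{\kappa\cdot\bx}$ changes only the term $H_\sys^R$ of $W_s^R$, and it does so by a bounded operator. This gives the first claim, for all $R_s^{\pm1}$. The second claim follows from the formula
\[
[a(k),R_\be]=-\int_0^\be R_\be R_s^{-1}[a(k),W_s^R]R_s\,ds
\]
and from $[a(k),R_\be^{-1}]=-R_\be^{-1}[a(k),R_\be]R_\be^{-1}$, by moving $e^{-ik\cdot x_R}$ to the left.

\emph{Statement 3).} The operator $x_L$ commutes with $R_s$, so $x_L^\dagger=x_L$. Put $y_s=R_s^{-1}x_RR_s$. Then $y_s-x_R$ is bounded, and $y_\be=x_R^\dagger$. Moreover,
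\[
\frac{dy_s}{ds}=R_s^{-1}[W_s^R,x_R]R_s=-R_s^{-1}[\cL_s,x_R]R_s=-[\cL,y_s].
\]
Integration over $s$ gives the claim, with $\cB=-\int_0^\be(y_s-x_R)\,ds$. \qed

\end{document}
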